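# Weak approximation for separably rationally connected varieties in every characteristic

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $k$ be an algebraically closed field of any characteristic, $B$ a smooth projective connected curve over $k$, and $K=k(B)$. For $b\in B(k)$ choose a local parameter $t=t_b$, and put $O_b=k[[t]]$ and $K_b=k((t))$.

A morphism $f:\mathbb P^1\to X$ is *very free* if $f^*T_X$ is ample. A smooth projective geometrically integral variety is *separably rationally connected* (SRC) if it carries a very free curve over the algebraic closure of its ground field. In characteristic zero this is equivalent to rational connectedness.

**Theorem 1.** *Let $X$ be a smooth projective SRC variety over $K$. For every finite set $\Sigma\subset B(k)$, the set $X(K)$ is dense in $\prod_{b\in\Sigma}X(K_b)$.*

This is the weak approximation conjecture of Hassett and Tschinkel, in arbitrary characteristic. There is no hypothesis on the reduction of $X$ at $\Sigma$.

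We also bound the degree of the approximating point. Fix an embedding $X\subset\mathbb P^N_K$. The *degree* of $x\in X(K)$ is the degree of the pullback of $\mathcal O(1)$ under the induced map $B\to\mathbb P^N$. For a field $\Omega$, two points of $\mathbb P^N(\Omega((t)))=\mathbb P^N(\Omega[[t]])$ are *congruent modulo $t^m$* if they have the same image in $\mathbb P^N(\Omega[t]/t^m)$.

**Theorem 2.** *In Theorem 1, fix points $x_b\in X(K_b)$ for $b\in\Sigma$. There is a constant $c$ such that, for every $m\ge1$, some $x\in X(K)$ of degree at most $cm$ satisfies $x\equiv x_b \bmod t_b^m$ for all $b\in\Sigma$.*

Linear growth is optimal. Two distinct points of degrees $d$ and $d'$ agree to order at most $d+d'$. So a bound $o(m)$ would force the approximations to be eventually constant, and each $x_b$ to be $K$-rational.

### Previous results

Rational points exist by Graber–Harris–Starr [GHS] and de Jong–Starr [dJS]. Hassett and Tschinkel [HT06], building on [KMM], proved weak approximation at places of good reduction and conjectured it at all places. Roth and Starr [RS] reduced it to a local deformation problem at the bad places.

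In characteristic zero, the classical known cases include:

- homogeneous spaces and del Pezzo surfaces of degree at least 4 [CTG];
- certain mild degenerations [HT08];
- complete intersections of low degree (see [Has]);
- cubic hypersurfaces [T15];
- isotrivial families [TZ].

In 2026, Du, Guo and Xie [DGX] proved an analytic approximation theorem for smooth complex fibrations with rationally connected fibres. Cao and Tian [CaT] report that weak approximation over $\mathbb C$ can be proved using a recent complex-analytic preprint. See also Wu [Wu] on approximation over real curves. I therefore claim no priority for Theorem 1 in characteristic zero.

In positive characteristic, to my knowledge, only special cases were known at bad places. The main ones are cubic hypersurfaces in characteristic at least 7 [T17, Theorem A.1], and certain Fano complete intersections at places of potentially good reduction [STZ].

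### What is new

Theorem 1 settles the problem in every positive characteristic, with a purely algebraic proof. For example, it covers:

- all smooth projective geometrically rational varieties, including del Pezzo surfaces of degrees 1, 2 and 3 in every characteristic;
- smooth Fano complete intersections of type $(d_1,\dots,d_r)$ and index at least 2 in characteristic $p>\max d_i$, at all places. These are SRC by [STZ].

I know of no earlier bound like Theorem 2 for general $X$, in any characteristic.

### Method

The strategy loosely resembles the chain method of Bonavero, Casagrande, Debarre and Druel [BCDD, §5], although none of their theorems is needed. That method has two parts.

First, rational curves are added one family at a time. Each family independent of the previous ones gives a definite gain in dimension, and the gains add up. We measure independence in an obstruction group $H^1$ instead of $N_1(X)$, attaching curves as in [KMM, GHS]. This gives a lifting theorem (§3), and counting the curves gives Theorem 2.

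Second, properness carries information from one end of a family of curves to the other. We carry a *marked branch* of a multisection. The prescribed local points are easily realized by branches of a multisection. In §5 we move that multisection in a pencil until all the marked branches lie on one section. The limit section may lose the prescribed jets, but it remains joined to them by local one-parameter families. The lifting theorem then restores the jets.

Degenerating multisections to produce sections is the idea of [GHS, dJS]. The lifting theorem is a version, for non-constant families, of the principle of [RS].

## 2. Standard facts

We assume $n=\dim X\ge1$. Besides the standard deformation theory of maps from $\mathbb P^1$ [K96, II.1 and II.3], we use the following results.

**(F1)** On a smooth projective SRC variety over an algebraically closed field, any two points, possibly equal, are $f(0)$ and $f(\infty)$ for some very free $f$. Being SRC is an open condition in smooth projective families [K96, IV.3.9 and IV.3.11].

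**(F2)** A smooth projective SRC variety over $K$ has a $K$-point [GHS, dJS].

**(F3)** The Weil restriction of a smooth projective scheme along a finite étale morphism of affine noetherian schemes is smooth and projective. It commutes with base change, and its geometric fibres are products of geometric fibres of the original scheme (see [BLR, 7.6]).

**(F4)** If $X$ is smooth, projective and SRC over $K_b$, every point of $X(K_b)$ is $f(\infty)$ for some very free $f$ defined over $K_b$. This holds over any large field ([K99, Theorem 1.4], [K04, Theorem 23]). It is used only for Theorem 2.

We write $\Omega(B)$ for the function field of $B_\Omega$.

**Lemma 3.** *Let $k\subset\Omega_0\subset\Omega$ be fields, and let $Y\subset\mathbb P^N$ be a projective scheme over $\Omega_0(B)$. Let $y_b\in Y(\Omega_0((t_b)))$ for $b$ in a finite set $\Sigma$. Suppose some point of $Y(\Omega(B))$ is congruent to every $y_b$ modulo $t_b^m$. Then there is such a point, of the same degree, in $Y(\Omega_1(B))$ for a finite extension $\Omega_1/\Omega_0$.*

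*Proof.* Take the closure of $Y$ in $\mathbb P^N\times B_{\Omega_0}$. Its sections of the given degree, with the prescribed restriction to $\sum_{b\in\Sigma}m[b]$, form a scheme of finite type over $\Omega_0$. This scheme has an $\Omega$-point, so it has a closed point. ∎

## 3. A lifting theorem

Put $R=k[[\varepsilon]]$, $L=k((\varepsilon))$ and $S=B\times\operatorname{Spec}R$. Identify $B$ with the special fibre of $S$. Let $\mathfrak o$ be the local ring of $S$ at the generic point of $B$. It is a discrete valuation ring containing $K$, with uniformizer $\varepsilon$, residue field $K$ and fraction field $L(B)$.

For $b\in B(k)$ put
$$A_b=\widehat{\mathcal O}_{S,b}=k[[t,\varepsilon]],\qquad \mathfrak o_b=(A_b)_{(\varepsilon)}.$$
Then $\mathfrak o_b\supset\mathfrak o$ is a discrete valuation ring with residue field $K_b$. We use two embeddings:
$$\mathfrak o_b\subset K_b[[\varepsilon]],\qquad \mathfrak o_b\subset L((t)).$$
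"Reduction" means reduction modulo $\varepsilon$. Congruences modulo $t^m$ refer to the second embedding.

**Proposition 4.** *Let $V\subset\mathbb P^N_{\mathfrak o}$ be smooth and projective over $\mathfrak o$, with SRC special fibre $V_0$, and let $\sigma\in V_0(K)$. Suppose that for every $b\in B(k)$ we are given $s_b\in V(\mathfrak o_b)$ with reduction $\sigma$. Then, for every finite $\Sigma$ and every $m\ge1$, some $x\in V(L(B))$ satisfies $x\equiv s_b\bmod t_b^m$ for all $b\in\Sigma$.*

*Proof.* Let $n$ be the relative dimension of $V$. Choose a standard affine chart $\mathbb A^N$ containing $\sigma$, and put $W=V\cap\mathbb A^N$. Points with reduction $\sigma$ lie in $W$, and we write them as $N$-tuples.

By (F1), $V$ spreads out to a smooth projective family $\mathcal V$ with SRC fibres over an open set $S^\circ\subset S$ meeting $B$. Put $\mathcal W=\mathcal V\cap\mathbb A^N$ and $B^\circ=B\cap S^\circ$. After shrinking $S^\circ$ and enlarging $\Sigma$, we may assume that $B^\circ=B\setminus\Sigma$ is affine and that $\sigma(B^\circ)\subset\mathcal W$. Put
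$$T=\sigma^*T_{\mathcal W/S^\circ}\subset\mathcal O_{B^\circ}^N .$$
If two points of $W(K_b[\varepsilon]/\varepsilon^{j+1})$ reduce to $\sigma$ and agree modulo $\varepsilon^j$, where $j\ge1$, then their difference is $\varepsilon^jv$ with $v\in T\otimes K_b$.

A *chart at $b$* consists of a $k$-vector space $\Xi$, a $k$-linear map $\delta:\Xi\to T\otimes K_b$ whose image $\Lambda_b$ is an $O_b$-lattice, and a map
$$\Phi:\varepsilon\,\Xi[[\varepsilon]]\longrightarrow W(\mathfrak o_b).$$
We require all values of $\Phi$ to reduce to $\sigma$. We also require, for $j\ge1$ and $\zeta\in\Xi$,
$$\xi'\equiv\xi+\varepsilon^j\zeta \pmod{\varepsilon^{j+1}}
\quad\Longrightarrow\quad
\Phi(\xi')\equiv\Phi(\xi)+\varepsilon^j\delta(\zeta)\pmod{\varepsilon^{j+1}}.\tag{1}$$

**Step 1. At each $b\in\Sigma$ there is a chart whose values are all congruent to $s_b$ modulo $t^m$.**

Reorder the coordinates so that the first $n$ define an étale map $W\to\mathbb A^n$ at $\sigma$. Write points as $s_b+(v',v'')$, where $v'$ has $n$ entries. Near $s_b$, the scheme $W_{\mathfrak o_b}$ is defined by $N-n$ equations whose Jacobian matrix in $v''$ is invertible at $s_b$. Multiplying by the inverse of that matrix puts the equations in the form
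$$v''=h(v',v'').\tag{2}$$
Here $h$ is a vector of polynomials over $\mathfrak o_b$, with no constant term and no linear term in $v''$ alone.

Choose $\Delta\in t^mA_b\setminus\varepsilon A_b$ such that $\Delta s_b$ and $\Delta h$ have coefficients in $A_b$. Substitute $v'=\Delta^2\xi$ and $v''=\Delta w$. Equation (2) becomes
$$w=\Delta^{-1}h(\Delta^2\xi,\Delta w).$$
Every monomial of $h$ acquires a factor $\Delta^2$, so the right side has coefficients in $A_b$. For $\xi\in\varepsilon A_b^n$, it is an $\varepsilon$-adic contraction of $\varepsilon A_b^{N-n}$. Let $w(\xi)$ be its fixed point, and set
$$\Xi=O_b^n,\qquad \Phi(\xi)=s_b+(\Delta^2\xi,\Delta w(\xi)).$$

By étaleness, (1) holds, where $\delta(\zeta)$ is the tangent vector whose first $n$ coordinates are $\bar\Delta^2\zeta$. Here $\bar\Delta\ne0$ is the reduction of $\Delta$. The image of $\delta$ is a lattice. Finally, $\Phi(\xi)-s_b\in t^mA_b^N$, which implies congruence modulo $t^m$ in $\mathbb P^N$.

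**Step 2. A rational curve gives a chart with a larger lattice.**

Let $b\in B^\circ$, and let $f:\mathbb P^1\to\mathcal V_b$ be very free with $f(0)=\sigma(b)$. Let $\lambda$ be the coordinate on $\mathbb P^1$, and put $v=f'(0)$. We construct a chart at $b$ with
$$\Lambda_b=(T\otimes O_b)+k\,t^{-1}\tilde v,\tag{3}$$
where $\tilde v\in T\otimes O_b$ lifts $v$.

Choose a coordinate projection $\operatorname{pr}:\mathcal W\to\mathbb A^n_{S^\circ}$ that is étale at $\sigma(b)$. Since $f$ is free, evaluation at $0$, from the relative scheme of maps $\mathbb P^1\to\mathcal V$ to $\mathcal V$, is smooth at $f$. So there is an $A_b$-morphism
$$\varphi:\mathbb P^1_{A_b[[y_1,\dots,y_n]]}\to\mathcal V_{A_b}$$
with closed fibre $f$ and with $\operatorname{pr}(\varphi_y(0))=\operatorname{pr}(\sigma)+y$. By étaleness, $\varphi_0(0)$ reduces to $\sigma$. In coordinates,
$$\varphi=(q_1/q_0,\dots,q_N/q_0),\qquad q_i\in A_b[[y]][\lambda],\quad \deg q_i\le\deg f,\tag{4}$$
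and $q_0(0)$ is a unit.

Put $\Xi=O_b^n\oplus k$. For $y\in\varepsilon A_b^n$ and $a\in\varepsilon R$, define
$$\Phi(y,a)=\varphi_y(a/t).$$
This is a point of $W(\mathfrak o_b)$ with reduction $\sigma$, because $a/t\in\varepsilon\mathfrak o_b$. Taylor expansion in $K_b[[\varepsilon]]$ gives (1) with
$$\delta(\zeta,\gamma)=(\partial_y\varphi)\zeta+\gamma t^{-1}\partial_\lambda\varphi,$$
the derivatives being taken at $\varepsilon=y=\lambda=0$. The first term ranges over $T\otimes O_b$, and $\partial_\lambda\varphi$ lifts $v$. This proves (3).

The vectors $v$ obtained in this way span the fibre of $T$ at $b$. Indeed, one such $f$ exists by (F1), and $H^1(f^*T_{\mathcal V_b}(-2))=0$. So on the deformations of $f$ fixing $f(0)$, the map recording the derivative at $0$ is smooth, hence open.

**Step 3. Adding independent curves removes the obstruction.**

Let $\mathcal E$ be the vector bundle on $B$ that equals $T$ on $B^\circ$ and has completed stalk $\Lambda_b$ at each $b\in\Sigma$.

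Suppose $H^1(B,\mathcal E)\ne0$. Serre duality gives a nonzero map $\omega:\mathcal E\to\omega_B$. Choose a point $b\in B^\circ$, not used before, where $\omega$ does not vanish. Choose $v$ as in Step 2 with $\omega(v)\ne0$, and enlarge $\mathcal E$ at $b$ to the lattice (3). The map $\omega$ does not extend to the larger bundle, so $h^1$ drops by one.

After $h^1(B,\mathcal E)$ such steps, we have charts $(\Xi_b,\delta_b,\Phi_b)$ at all points of a finite set $\Sigma'\supset\Sigma$, and the resulting bundle has $H^1=0$. With $U=B\setminus\Sigma'$, this vanishing says that
$$\bigoplus_{b\in\Sigma'}T\otimes K_b=\Gamma(U,T)+\bigoplus_{b\in\Sigma'}\Lambda_b.\tag{5}$$

**Step 4. Formal gluing.**

We construct sections $x^{(j)}$ of $\mathcal W$ over $U\times\operatorname{Spec}R/\varepsilon^j$, and parameters $\xi_b^{(j)}$, such that
$$x^{(j)}\equiv\Phi_b(\xi_b^{(j)})\pmod{\varepsilon^j}\qquad(b\in\Sigma').$$
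Start with $x^{(1)}=\sigma$ and $\xi_b^{(1)}=0$.

Since $U$ is affine and $\mathcal W$ is smooth, $x^{(j)}$ lifts to a section $\tilde x$ modulo $\varepsilon^{j+1}$. We have $\tilde x-\Phi_b(\xi_b^{(j)})\equiv\varepsilon^jv_b$ with $v_b\in T\otimes K_b$. By (5), write $v_b=v+\delta_b(\zeta_b)$ with $v\in\Gamma(U,T)$. By (1), the choices
$$x^{(j+1)}=\tilde x-\varepsilon^jv,\qquad \xi_b^{(j+1)}=\xi_b^{(j)}+\varepsilon^j\zeta_b$$
complete the induction step.

In the limit we obtain $x\in\mathcal O(U)[[\varepsilon]]^N$ and parameters $\xi_b$. For each $b\in\Sigma'$, the image of $x$ in $K_b[[\varepsilon]]^N$ is $\Phi_b(\xi_b)\in W(\mathfrak o_b)$.

**Step 5. Algebraization.**

This is a standard patching argument (compare [HH]). By Weierstrass preparation, for each $b\in\Sigma'$ there is a distinguished polynomial $p_b\in R[t_b]$ with $p_b\Phi_b(\xi_b)\in A_b^N$.

Let $Z_b$ be the part of the divisor of $p_b$ on $S$ that passes through $b$. A horizontal prime divisor of $S$ is finite over the complete ring $R$, so it meets $B$ in just one point. Hence $Z=\sum Z_b$ is disjoint from $U$ and has local equation $p_b$ at $b$.

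Each coordinate of $x$ therefore defines a compatible system of sections of $\mathcal O_S(Z)$ modulo $\varepsilon^j$; regularity at $b$ can be checked after completion. By the theorem on formal functions, the coordinates come from $H^0(S,\mathcal O_S(Z))\subset\mathfrak o$.

Thus $x\in W(\mathfrak o)$, and $x=\Phi_b(\xi_b)$ in $W(\mathfrak o_b)$. Step 1 gives the required congruences. For later use, note that
$$\deg x\le\sum_{b\in\Sigma'}\deg p_b.\tag{6}$$
∎

## 4. From local families to rational points

From now on $X\subset\mathbb P^N_K$ is smooth, projective and SRC. The next corollary is essentially the principle of [RS].

**Corollary 5.** *Let $\sigma\in X(K)$, let $\Sigma$ be finite, and let $x_b\in X(K_b)$ for $b\in\Sigma$. Suppose that for each $b\in\Sigma$ there is $s_b\in X(\mathfrak o_b)$ with reduction $\sigma$ and with $s_b\equiv x_b\bmod t^m$. Then some point of $X(K)$ is congruent to every $x_b$ modulo $t^m$.*

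*Proof.* Apply Proposition 4 to $X\otimes_K\mathfrak o$, with $s_b=\sigma$ for $b\notin\Sigma$. Then apply Lemma 3 with $\Omega_0=k$. ∎

Let $\mathcal X$ be the closure of $X$ in $\mathbb P^N\times B$. Call $b$ *good* if $\mathcal X\to B$ is smooth over $b$ with SRC fibre, and *bad* otherwise. There are finitely many bad places. We recover the theorem of [HT06] in the form we need, using an idea of Hassett recorded in [RS].

**Corollary 6.** *Let $\sigma\in X(K)$, and let $x_b\in X(K_b)$ for $b$ in a finite set $\Sigma$. If $x_b=\sigma$ for every bad $b\in\Sigma$, then $(x_b)$ lies in the closure of $X(K)$.*

*Proof.* At a bad place take $s_b=\sigma$. At a good place, (F1) gives a very free $f$ in $\mathcal X_b$ with $f(0)=\sigma(b)$ and $f(\infty)=x_b(b)$. Since $H^1(f^*T_{\mathcal X_b}(-2))=0$, it lifts to $\varphi:\mathbb P^1_{O_b}\to\mathcal X_{O_b}$ with $\varphi(0)=\sigma$ and $\varphi(\infty)=x_b$.

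Put $s_b=\varphi(\varepsilon/t^m)$. The point $\varepsilon/t^m$ has reduction $0$, and in $\mathbb P^1(L[[t]])$ it is congruent to $\infty$ modulo $t^m$. So Corollary 5 applies. ∎

## 5. Proof of Theorem 1

Fix points $x_b\in X(K_b)$ for $b\in\Sigma$, and fix $m\ge1$. By (F2), choose $\sigma_0\in X(K)$. Enlarge $\Sigma$ so that it is nonempty and contains all bad places, taking $x_b=\sigma_0$ at the new places.

### 5.1. A multisection with marked branches

For each $b\in\Sigma$ there are a finite separable extension $E_b/K$ inside $K_b$ and a point $g_b\in X(E_b)$ with $g_b\equiv x_b\bmod t^m$. To see this, take an étale $K$-morphism from a neighbourhood of $x_b$ to $\mathbb A^n$. Approximate the image of $x_b$ by a $K$-point, and lift that point by the inverse function theorem.

Put $E=\prod_{b\in\Sigma}E_b$, $d=\dim_KE$ and $g=(g_b)\in X(E)$. Let $C\to B$ be the normalization of $B$ in $E$; it may be disconnected. The map $E\to E_b\subset K_b$ determines a point $c_b\in C$ over $b$, at which $C\to B$ is étale.

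Consider the elements of $E$ that are regular above $\Sigma$, vanish at every $c_b$, and equal $1$ at all other points above $\Sigma$. They form a coset of a lattice over the semilocal ring of $B$ at $\Sigma$, so they are Zariski dense in the $K$-vector space $E$. The generators of the étale algebra $E$ form a nonempty Zariski open set. So one of these elements is a generator.

We obtain $E=K[u]/(P_0)$, where $P_0$ is monic and separable, has coefficients regular at $\Sigma$, and satisfies
$$P_0\equiv u(u-1)^{d-1}\pmod{t_b}\qquad(b\in\Sigma).$$
The map $E\to K_b$ sends $u$ to the unique root $\alpha_b\in tO_b$ of $P_0$. Writing $g(\alpha_b)$ for the image of $g$, we have
$$g(\alpha_b)\equiv x_b\pmod{t^m}.\tag{7}$$

### 5.2. A pencil that is trivial near $\Sigma$

Let $e=\max_{b\in\Sigma}\operatorname{ord}_b\operatorname{disc}(P_0)$. By weak approximation in the field $K$, choose $a\in K$ and a monic $Q\in K[u]$ of degree $d-1$, both regular at $\Sigma$, such that
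$$a\equiv\alpha_b,\qquad Q\equiv P_0/(u-\alpha_b)\pmod{t_b^{2e+1}}\qquad(b\in\Sigma).$$
Set
$$P_1=(u-a)Q,\qquad P_\varepsilon=(1-\varepsilon)P_0+\varepsilon P_1 .$$
Then $a$ is a simple root of $P_1$, since $P_1'(a)$ is a unit at $\Sigma$. Also $P_\varepsilon\equiv P_0\bmod \varepsilon t_b^{2e+1}$ for $b\in\Sigma$.

Fix $b\in\Sigma$. By Hensel's lemma, $P_\varepsilon$ has a unique root $\beta_b(\varepsilon)\in t\,k[\varepsilon][[t]]$. Uniqueness gives
$$\beta_b(0)=\alpha_b,\qquad \beta_b(1)=a.\tag{8}$$
So at $\varepsilon=1$ all the marked branches lie on the section $u=a$.

Put $M_b=k[\varepsilon][[t]][u]/(P_\varepsilon)$. This ring is $t$-adically complete.

**Claim.** *There is $u'\in M_b$ with $P_0(u')=0$ and $u'\equiv u\bmod\varepsilon t$.*

In $M_b$ we have $P_0(u)=\varepsilon t^{2e+1}z$ for some $z$. By the choice of $e$, we can write $t^e=G_1P_0+G_2P_0'$ with $G_1,G_2\in O_b[u]$. Thus
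$$G_2(u)P_0'(u)=t^e\bigl(1-\varepsilon t^{e+1}G_1(u)z\bigr).$$
The last factor is a unit, so $\rho P_0'(u)=t^e$ for some $\rho\in M_b$. For $u'=u+\varepsilon t^{e+1}\rho w$, Taylor's formula gives
$$P_0(u')=\varepsilon t^{2e+1}\bigl(z+w+\varepsilon t\,\Theta(w)\bigr)$$
with $\Theta\in M_b[w]$. The equation $z+w+\varepsilon t\,\Theta(w)=0$ is solved by $t$-adic iteration. This proves the claim.

Let $\theta_b:E\to M_b[1/t]$ be the $K$-algebra homomorphism $u\mapsto u'$. It has two properties.

**(a)** Modulo $\varepsilon$, it is the natural map $E\to E\otimes_KK_b$.

**(b)** Its composite with $u\mapsto\beta_b(\varepsilon)$ is the constant map $u\mapsto\alpha_b$.

For (b), the image of $u'$ is a root of $P_0$ in $t\,k[\varepsilon][[t]]$, and $\alpha_b$ is the only such root.

### 5.3. Adjusting $g$ at the other places

Let $b\notin\Sigma$, so that $b$ is good. Choose $\nu\ge0$ such that the monic polynomial $P^b_\varepsilon(u_b)=t^{\nu d}P_\varepsilon(t^{-\nu}u_b)$ has coefficients in $O_b[\varepsilon]$. Take $\nu=0$ whenever possible. Put
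$$N_b=A_b[u_b]/(P^b_\varepsilon).$$
This is a finite free $A_b$-algebra, and $N_b\otimes_{A_b}\mathfrak o_b=\mathfrak o_b[u]/(P_\varepsilon)$.

The ring $N_b/\varepsilon N_b$ is an order in the integral closure $\widetilde O_b$ of $O_b$ in $E\otimes_KK_b$. It equals $\widetilde O_b$ outside a finite set $\Sigma_1$ of good places. Choose $\ell\ge1$ such that $t^\ell\widetilde O_b\subset N_b/\varepsilon N_b$ for all $b\in\Sigma_1$.

Apply Corollary 6 over each component of $C$, with $g$ as the given rational point. The places above $\Sigma_1$ are good for $\mathcal X\times_BC$. We may therefore replace $g$ by a point of $X(E)$ that still satisfies (7), and that is congruent to $\sigma_0$ modulo $t_b^\ell\widetilde O_b$ for all $b\in\Sigma_1$. The algebra $E$ and the pencil $P_\varepsilon$ are unchanged.

For every $b\notin\Sigma$, the point $g\in\mathcal X(\widetilde O_b)$ now comes from $\mathcal X(N_b/\varepsilon N_b)$. This is clear if $b\notin\Sigma_1$. If $b\in\Sigma_1$, the coordinates of $g$ in an affine chart containing $\sigma_0(b)$ lie in $O_b+t^\ell\widetilde O_b$.

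Now $\mathcal X$ is smooth over $O_b$, and $N_b$ is a finite product of complete local rings. Hence
$$g\ \text{ lifts to a point of }\ \mathcal X(N_b)\qquad\text{for every }b\notin\Sigma.\tag{9}$$

### 5.4. Moving $g$ along the pencil

Since $P_0$ is separable, $P_\varepsilon$ defines a finite étale algebra over $K[\varepsilon]_{(\varepsilon)}$. Let $Y$ be the corresponding Weil restriction of $X$. For a $K[\varepsilon]_{(\varepsilon)}$-algebra $A$ we have
$$Y(A)=X\bigl(A[u]/(P_\varepsilon)\bigr).$$
By (F3), $Y$ is smooth and projective, and we fix a projective embedding. Its special fibre $Y_0$ is geometrically $X^d$, hence SRC. We regard $g$ as a point of $Y_0(K)=X(E)$.

At every place $b$, the point $g$ lifts to $Y(\mathfrak o_b)$. For $b\notin\Sigma$ this is (9). For $b\in\Sigma$, property (a) shows that
$$y_b=\theta_b(g)\in X(M_b[1/t])$$
gives a lift. As a point of $Y(L((t)))$, this lift is defined over $k(\varepsilon)((t))$.

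For $b\in\Sigma$, the substitution $u\mapsto\beta_b(\varepsilon)$ defines a morphism $\pi_b:Y\to X$ over $k(\varepsilon)((t))$. Property (b) gives $\pi_b(y_b)=g(\alpha_b)$.

Near $y_b$, the morphism $\pi_b$ is given by fixed rational functions. So there is an integer $m'$ with the following property. For every extension $\Omega/k(\varepsilon)$, a point of $Y(\Omega((t)))$ congruent to $y_b$ modulo $t^{m'}$ is sent by $\pi_b$ to a point congruent to $g(\alpha_b)$ modulo $t^m$.

Apply Proposition 4 to $Y\otimes\mathfrak o$ with precision $m'$, and then Lemma 3 with $\Omega_0=k(\varepsilon)$. Using (7), we obtain a **finite** extension $\Omega_1/k(\varepsilon)$ and a point
$$y\in X\bigl(\Omega_1(B)[u]/(P_\varepsilon)\bigr)$$
such that
$$\pi_b(y)\equiv x_b\pmod{t_b^m}\qquad(b\in\Sigma).\tag{10}$$

### 5.5. The other end of the pencil

The field $\Omega_1$ is the function field of a smooth projective curve over $k$, which maps onto the $\varepsilon$-line. Choose a point of this curve above $\varepsilon=1$, and a local parameter $\eta$ there. This gives an embedding
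$$\Omega_1\subset L'=k((\eta))\qquad\text{with}\qquad\varepsilon\in1+\eta\,k[[\eta]].$$
Let $\mathfrak o'$ and $\mathfrak o'_b$ be the rings of §3, formed with $\eta$ in place of $\varepsilon$.

The algebra $\mathfrak o'[u]/(P_\varepsilon)$ reduces modulo $\eta$ to $K[u]/(P_1)$. Let $\mathfrak r$ be its localization at the maximal ideal $(\eta,u-a)$. Since $a$ is a simple root of $P_1$, the algebra is étale over $\mathfrak o'$ at this point. So $\mathfrak r$ is a discrete valuation ring with uniformizer $\eta$ and residue field $K$.

The point $y$ gives a point of $X(\mathfrak r[1/\eta])$. Since $X$ is proper, it extends to a point $s\in X(\mathfrak r)$. Let $\sigma\in X(K)$ be the reduction of $s$ modulo $\eta$.

Let $b\in\Sigma$. By (8), the root $\beta_b(\varepsilon)\in k[\varepsilon][[t]]\subset k[[t,\eta]]$ is congruent to $a$ modulo $\eta$. So $u\mapsto\beta_b(\varepsilon)$ defines a local homomorphism $\mathfrak r\to\mathfrak o'_b$, which induces the inclusion $K\subset K_b$ on residue fields.

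Let $s_b\in X(\mathfrak o'_b)$ be the image of $s$. Its reduction is $\sigma$, the same rational point for every $b\in\Sigma$. Its image in $X(L'((t)))$ is $\pi_b(y)$, which is congruent to $x_b$ modulo $t^m$ by (10).

Corollary 5, applied with the parameter $\eta$, now gives a point of $X(K)$ congruent to every $x_b$ modulo $t_b^m$. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

All implied constants in this section are independent of $m$.

For each $b\in\Sigma$, (F4) gives a very free curve over $K_b$ sending $\infty$ to $x_b$. On the scheme of maps sending $\infty$ to $x_b$, evaluation at $0$ is smooth at this curve. So its image on $K_b$-points contains a nonempty open subset of $X(K_b)$. By Theorem 1, there are $\sigma\in X(K)$ and morphisms
$$\psi_b:\mathbb P^1_{K_b}\to X_{K_b},\qquad \psi_b(0)=\sigma,\quad\psi_b(\infty)=x_b.$$

Write $\psi_b$ using binary forms with coefficients in $O_b$, and let $\kappa$ be the least valuation of their values at $\infty$. Then
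$$s_b=\psi_b(\varepsilon/t^{m+\kappa})\in X(\mathfrak o_b)$$
has reduction $\sigma$ and is congruent to $x_b$ modulo $t^m$.

We run the proof of Proposition 4 for $V=X\otimes_K\mathfrak o$ and these points, and estimate the right side of (6). The initial enlargement of $\Sigma$ does not depend on $m$. At the added places we take $\psi_b$ constant, equal to $\sigma$.

**The places of $\Sigma$.** The normal form (2) can be constructed once, over $K_b[\lambda]_{(\lambda)}$, at the point $\psi_b(\lambda)$. The coordinates of this point and the coefficients of $h$ can be written as fractions of polynomials in $O_b[\lambda]$. We may take a common denominator $q$ with $q(0)\ne0$, and a bound $D$ on all the degrees. Neither depends on $m$.

After substituting $\lambda=\varepsilon/t^{m+\kappa}$, we may take
$$\Delta=t^{\,m+(m+\kappa)D}\,q(\varepsilon/t^{m+\kappa})$$
in Step 1. Its reduction has order $O(m)$. Since $\Delta$ clears the denominators of every value of $\Phi_b$, Weierstrass preparation lets us take $\deg p_b=O(m)$.

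**The number of added curves.** For $b\in\Sigma$, the lattice $\Lambda_b$ is $\bar\Delta^2$ times a fixed lattice. So the initial bundle $\mathcal E$ of Step 3 has colength $O(m)$ in a fixed vector bundle, and $h^1(B,\mathcal E)=O(m)$. Step 3 therefore adds $O(m)$ curves.

**The contribution of each curve.** Spread out a very free curve through $\sigma$ on $X_{\overline K}$, of degree $d_0$ say. For all but finitely many $b$, this gives a very free curve of degree $d_0$ through $\sigma(b)$. Step 3 can use these places and deformations of these curves.

In the notation of (4), the element $t^{d_0}q_0(a/t)\in A_b$ clears the denominators of $\Phi_b(y,a)$. Its reduction is $t^{d_0}$ times a unit. So we can take $\deg p_b\le d_0$ at each added place.

By (6), the resulting point of $X(L(B))$ has degree $O(m)$. Lemma 3 with $\Omega_0=k$ gives a point of $X(K)$ of the same degree, satisfying the same congruences. ∎
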